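\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathbb{E}_\nu}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tro}{tr^{\circ}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\newcommand{\e}{\epsilon}
\newcommand{\tO}{\widetilde{O}}

\begin{document}
\title[Word Values in Compact Simple Groups]
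{On the Distribution of Word Values in Compact Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-trivial word which is not a proper power is almost
uniform on compact simple Lie groups of large rank: in rank $r$, the law of
its value is within $O(r^{-1/500})$ of Haar measure in total variation.
Proper powers are not almost uniform. As a consequence, the eigenvalues of a
non-power word in independent Haar unitary matrices obey the same limit laws,
on every scale, as those of a single Haar unitary or special unitary matrix.
\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be an element of the free group $F=F_d$, and let $G$ be a compact
group with Haar probability measure $\mu_G$. Evaluating $w$ at $d$
independent random elements of $G$ gives a probability measure $P_{w,G}$.
The word is \emph{almost uniform} on a family of groups if the total
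variation norm $\Vert P_{w,G}-\mu_G\Vert_1$ tends to $0$ along the family.
The basic problem is to decide which words have this property on large
simple groups.

For finite simple groups, Garion and Shalev \cite{GS} proved it for
$[x_1,x_2]$ and $x_1^2x_2^2$. Larsen and Shalev \cite{LS} proved it for
$x_1^{m_1}x_2^{m_2}$, and for the non-trivial words in which each variable
occurs once with each sign. Larsen, Shalev and Tiep \cite{LST} then treated
all products of two non-trivial words in disjoint variables. In each of these
cases the shape of the word gives a formula for the Fourier coefficients of
$P_{w,G}$, or expresses $P_{w,G}$ as a convolution. A general word offers
neither.

In this paper we solve the problem for all words, in the family of compact
simple Lie groups of rank tending to infinity.

\begin{thm}
\label{main}
Let $1\ne w\in F_d$ be a word which is not a proper power. There is a
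constant $C_w$ such that
$$\Vert P_{w,G}-\mu_G\Vert_1\le C_w\,r^{-1/500}$$
for every compact connected simple Lie group $G$ of rank $r$.
\end{thm}

We have not tried to optimize the exponent. The constant must depend on $w$,
since Thom \cite{Th} constructed non-trivial words whose image in a given
$\SU(n)$ is arbitrarily small. Our method uses the differentiable structure
of $G$, and we make no claim about finite groups.

Earlier work on general words in these groups is of two kinds. The first
concerns traces of words in large random matrices. Voiculescu \cite{Vo} found
their first order behavior, Mingo, \'Sniady and Speicher \cite{MSS} and
R\u adulescu \cite{Ra} found their Gaussian fluctuations, and Magee and Puder
\cite{MP} described the full expansion of their moments. These results show
that any fixed number of the traces $\tr w^k$ behave as they would for a Haar
matrix. The second kind bounds the Fourier coefficients of $P_{w,G}$, and
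yields regularity and mixing for its convolution powers; see Avni and Glazer
\cite{AG}, Avni, Glazer and Larsen \cite{AGL}, and the recent paper
\cite{Mix}. Theorem~\ref{main} applies to all measurable sets and requires no
convolution. In particular it sees individual eigenvalues.

\begin{cor}
\label{cue}
Let $w$ be as in Theorem~\ref{main}. Then $P_{w,\U(n)}$ is within
$O_w(n^{-1/500})$, in total variation, of $\mu_{\U(n)}$ if $w\notin[F,F]$,
and of $\mu_{\SU(n)}$ if $w\in[F,F]$.
\end{cor}

Thus every limit theorem in distribution for the circular unitary ensemble
holds for $w$ (multiplied by a random phase if $w\in[F,F]$). Examples are the
convergence of the rescaled eigenvalues to the sine process, the central
limit theorem for the logarithm of the characteristic polynomial \cite{KS},
and the law of the smallest gaps \cite{BB}.

The remaining non-trivial words are covered by the following statement.

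\begin{prop}
\label{powers}
Let $w=v^m$, where $m\ge2$ and $v\ne1$ is not a proper power. Then
$\Vert P_{w,G}-P_{x^m,G}\Vert_1\le C_v\,r^{-1/500}$ for $G$ as in
Theorem~\ref{main}, but $w$ is not almost uniform on the groups $\SU(n)$.
\end{prop}

Here is the plan of the proof. Let $g$ be the value of $w$. Integrating by
parts in one variable shows that the law of $g$ satisfies the Laplace
equation weakly, up to error terms whose coefficients are conditional
expectations $\E[\Ad u\mid g]$, where $u$ is a proper prefix of $w$. We need
these operators to be small in the Hilbert--Schmidt norm. In \S3 we show that
the entries of $u$ in an eigenbasis of $g$ have size at most about
$n^{-1/2}$, where $n$ is the size of the matrices. This is best possible, but
it only bounds the norm by about $1$. The missing cancellation is found in
\S4. There we construct vector fields which fix the conjugacy class of $g$
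and rotate two of its eigenvectors into one another. They allow us to replace
single eigenvectors by averages over short arcs of the spectrum, and the
averages are known from \S3. The construction depends on an estimate in the
adjoint representation, proved in \S2. The heat flow finishes the proof in
\S5, and the last section deduces Corollary~\ref{cue} and
Proposition~\ref{powers}.

Several of the tools are adapted from other settings. The argument of \S2
follows Hastings' treatment of quantum expanders \cite{Ha}; for operators not
depending on $n$, sharp results of this type are due to Bordenave and Collins
\cite{BC}. The self-improving estimate of \S3 is modeled on the proof by
Cipolloni, Erd\H os and Schr\"oder \cite{CES} of eigenstate thermalization
for Wigner matrices. The rapid mixing of eigenvectors with nearby eigenvalues
is also the principle behind the work of Bourgade and Yau \cite{BY}. Finally,
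\S5 is a form of Stein's method. It was combined with the heat kernel of a
compact group by Fulman \cite{Fu}, and the observation that regularity enters
only through a logarithm is due to Ledoux, Nourdin and Peccati \cite{LNP}.

\section{Traces of Short Words}

In this section we set up integration by parts and use it to show that the
centralizer of $g$ is nearly orthogonal to its conjugates by other words.

Until the end of \S5, $w$ is as in Theorem~\ref{main}. Conjugating $w$, and
permuting or inverting the generators, we may assume that $w$ is cyclically
reduced, of length $\ell\ge2$, with first letter $x_1$. Let
$W=\langle w\rangle$, and call $h\in F$ \emph{transverse} if $h\notin W$.
Since $w$ is not a proper power, $W$ is the centralizer of each of its
non-trivial elements, and
\begin{equation}
\label{malnormal}
hWh^{-1}\cap W=1\quad\text{for every transverse }h.
\end{equation}

Total variation does not increase under quotient maps, and groups of bounded
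rank can be absorbed in $C_w$. It therefore suffices to treat $\SU(n)$,
$\Spin(n)$ and $\Sp(n/2)$ for large $n$. Each acts unitarily on $\C^n$. In
this section and the next we take instead $G=\U(n)$, $\SO(n)$ or $\Sp(n/2)$,
and we put $s=0$, $1$ or $-1$ respectively. If $s\ne0$, then $A^\dagger$
denotes the adjoint of $A$ for the invariant bilinear form, so that
$x^\dagger=x^{-1}$ on $G$. We write $\langle A,B\rangle=\tr AB^*$, with
associated norm $\Vert\cdot\Vert_2$, and $\Vert\cdot\Vert$ for the operator
norm.

The $x_i$ are independent Haar elements. We identify an element $A$ of $F$,
or of $\ell^1(F)$, with the random matrix which it defines, and we write $g$
for the value of $w$. Let $\tau(A)$ be the coefficient of $1$ in $A$, and let
$$\tro A=\tr A-n\tau(A).$$
Implied constants may depend on the fixed words under discussion. We write
$X\prec Y$ if, for all $\e,D>0$, the probability that $|X|>n^\e Y$ is
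$O_{\e,D}(n^{-D})$.

We use concentration of measure in the following form
\cite[Theorem~5.17]{Me}. If a real function $f$ on $G^d$ is $K$-Lipschitz for
the Hilbert--Schmidt metric, then $|f-\E f|>t$ has probability at most
$2\exp(-cnt^2/K^2)$, where $c>0$ is absolute.

Fix a letter $y\in\{x_i^{\pm1}\}$; unless we say otherwise, $y=x_1$. For $E$
in the Lie algebra $\fg$, let $\partial_E$ be the derivative at $t=0$ under
$y\mapsto e^{tE}y$. Extend this linearly to $\fg_\C$, and pointwise to
$\fg_\C$-valued functions $A$ on $G^d$. Let $\dv A$ be the trace of
$E\mapsto\partial_EA$. Invariance of Haar measure gives
\begin{equation}
\label{ibp}
\E[\partial_Af+f\dv A]=0.
\end{equation}
For an arbitrary matrix-valued function $A$, put $A^\natural=A$ if $s=0$ and
$A^\natural=A-A^\dagger$ otherwise, and set
$$D_A=\partial_{A^\natural},\qquad \delta(A)=\dv A^\natural.$$

Spell $\gamma\in F$ as a product of letters. Each occurrence of $y$ gives a
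positive \emph{cut} $\gamma=\gamma'\gamma''$ just before it, and each
occurrence of $y^{-1}$ gives a negative cut just after it. The signed sum
$\sum\pm\gamma'\otimes\gamma''$ does not depend on the spelling, and
$\partial_E\gamma=\sum\pm\gamma'E\gamma''$. On $M_n(\C)$, the map
$E\mapsto PEQ$ has trace $\tr P\tr Q$, and $E\mapsto PE^\dagger Q$ has trace
$s\tr PQ^\dagger$. Hence
\begin{equation}
\label{loop0}
\delta(\gamma)=\sum\pm\bigl(\tr\gamma'\tr\gamma''
 -s\tr(\gamma'(\gamma'')^{-1})\bigr).
\end{equation}
Call $\gamma$ \emph{anchored} if its reduced form begins with $y$ and does
not end with $y^{-1}$. Only the first cut of this reduced form has a trivial
factor, so in this case
\begin{equation}
\label{loop}
\delta(\gamma)=n\tr\gamma+\sum\pm\bigl(\tro\gamma'\tro\gamma''
 -s\tr(\gamma'(\gamma'')^{-1})\bigr).
\end{equation}
We refer to the terms containing $s$ as \emph{twisted}.

\begin{lemma}
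\label{short}
Let $\gamma\ne1$ have length $q\le n^{1/4}$. Let $e$ be the largest integer
such that $\gamma$ is an $e$th power, and let $\iota$ be $1$ for even $e$ and
$0$ for odd $e$. Then, uniformly in $\gamma$, we have
$\E|\tr\gamma|^p=O_p(q^p)$ for all $p\ge1$, and
$$\E\tr\gamma=s\iota+O(q^3/n),\qquad
\E|\tr\gamma|^2=e+s^2\iota+O(q^4/n).$$
In particular, $\tro\gamma\prec1$ for each fixed $\gamma\in F$.
\end{lemma}

\begin{proof}
We may take $\gamma$ cyclically reduced, with first letter $y$. Its trace is
$O(q\sqrt n)$-Lipschitz, so its $p$th central moment is $O_p(q^p)$. Let $m_q$
be the maximum of $|\E\tr\gamma|$ over non-trivial words of length at most
$q$, with $m_0=0$. There are $\iota$ cuts with $\gamma'=\gamma''$, and such a
cut is positive. As $\E\,\delta(\gamma)=0$, equation (\ref{loop}) gives
$$nm_q\le q(m_{q-1}+O(q))^2+n+qm_q.$$
By induction, $m_q\le2$ for $q\le2n^{1/4}$ and large $n$. This proves the
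moment bound in that range, and (\ref{loop}) then gives the mean.

Next apply (\ref{ibp}) to $\gamma^\natural$ and $f=\tr\gamma^{-1}$. We have
\begin{gather*}
\E f\delta(\gamma)=n\E|\tr\gamma|^2-ns^2\iota+O(q^4),\\
D_\gamma f=-\sum\pm\tr\bigl((\gamma'')^{-1}\gamma^\natural(\gamma')^{-1}\bigr).
\end{gather*}
A word in the last sum is trivial only if $\gamma''\gamma'=\gamma^{\pm1}$.
Now $\gamma$ is not conjugate to its inverse, and $\gamma''\gamma'=\gamma$
for exactly $e$ cuts, all positive. Thus $\E D_\gamma f=-ne+O(q^2)$.
\end{proof}

Let $\Ad$ denote the action on $\fg_\C$, or on its traceless part when
$G=\U(n)$. Put
$$M=\lfloor n^{1/5}\rfloor,\qquad \cA=\frac1M\sum_{j=1}^M\Ad g^j.$$

\begin{prop}
\label{adjoint}
For each transverse $h$, we have $\Vert\cA\,(\Ad h)\,\cA\Vert\prec n^{-1/110}$.
\end{prop}

\begin{proof}
By (\ref{malnormal}), $a=w$ and $b=hwh^{-1}$ do not commute, so they freely
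generate a subgroup $H$. Let $X=\cA(\Ad h)\cA$ and $p=11$. The trace of
$(XX^*)^p$ is the average of $\tr\Ad\gamma$ over the words
$$\gamma=a^{t_1}b^{t_2}\cdots a^{t_{2p-1}}b^{t_{2p}},$$
where the $t_i$ are independent, each being a difference of two uniform
elements of $\{1,\dots,M\}$. No value of $t_i$ has probability above $1/M$.

Call $\gamma$ degenerate if it is conjugate in $H$ to a power of $a$ or $b$.
Reduce $\gamma$ cyclically by repeatedly deleting a syllable of exponent zero
and merging its neighbors. A degenerate word requires $p$ deletions, so the
$t_i$ sum to zero on $p$ disjoint non-empty sets of indices. This has
probability $O(M^{-p})$.

Suppose that $\gamma=v^e$ is not degenerate. By M.~Hall's theorem
\cite[Proposition~I.3.10]{LyS}, $H$ is a free factor of a subgroup of finite
index in $F$. Free factors are closed under taking roots, so the least
$j\ge1$ with $v^j\in H$ is bounded. Counting syllables gives $e/j\le p$.
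Hence $e=O(1)$.

Now fix $t_2,\dots,t_{2p}$ and write $\gamma=w^{t_1}\gamma_0$. If $\gamma$ is
not degenerate, then $\gamma_0\notin W$. Suppose that two values $t,t'$ of
$t_1$ with $|t-t'|\ge2$ give proper powers $v^e$ and $v_1^{e_1}$. Then
$w^{t-t'}=v^ev_1^{-e_1}$. By the theorem of Lyndon and Sch\"utzenberger
\cite{LySc}, such a relation, with all exponents at least $2$ in absolute
value, forces $w$, $v$ and $v_1$ to commute. This contradicts
$\gamma_0\notin W$. So non-degenerate proper powers have probability at most
$2/M$.

We have $\tr\Ad\gamma=|\tr\gamma|^2-1$ if $s=0$, and
$\tr\Ad\gamma=(|\tr\gamma|^2-s\tr\gamma^2)/2$ otherwise. By
Lemma~\ref{short}, its mean is $O(M^4/n)$ when $e=1$, and $O(1)$ when $e$ is
bounded. Therefore
$$\E\Vert X\Vert^{22}=O(n^2M^{-11}+M^{-1}+M^4/n)=O(n^{-1/5}).$$
Since $\Vert X\Vert$ is $O(M)$-Lipschitz, concentration completes the proof.
\end{proof}

\section{Eigenvalues and Eigenvectors of Word Values}

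We now study $g$ on arcs which contain $n^\omega$ eigenvalues, for any fixed
$\omega\in(0,1)$. Put $N=n^\omega$ and $\eta=N/n$. For $|z|<1$, let
$$R_z=\sum_{j\ge0}z^jw^j,\qquad K_z=R_z+R_z^*-1=(1-|z|^2)R_zR_z^*.$$
Thus $K_z$ is the Poisson kernel evaluated at $g$. We have
$\partial_ER_z=zR_z(\partial_Ew)R_z$. All quantities below are
$n^{O(1)}$-Lipschitz in the parameters $z$. By a union bound over a grid, our
estimates therefore hold simultaneously for all the parameters in question.

\begin{prop}
\label{local}
If $h$ is a prefix of $w$ or an element of $W$, then
$\tro(R_zh)\prec\eta^{-1}$ for $|z|=1-\eta$. The number of eigenvalues of $g$
in any arc of length $\eta$ is $\prec N$.
\end{prop}

\begin{proof}
Write $www\cdots=y_1y_2\cdots$ and $p_j=y_1\cdots y_j$. For $j,k$ modulo
$\ell$, let
$$A_{j,k}=\sum_{m\ge1,\ m\equiv k}\zeta^m\,y_{j+1}\cdots y_{j+m},
\qquad T_{j,k}=\tr A_{j,k},$$
where $t:=1-|\zeta|\ge\eta/\ell$. For $1\le k\le\ell$ and $z=\zeta^\ell$, we
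have $A_{j,k}=\zeta^kp_j^{-1}R_zp_{j+k}$. Put
$$\Theta=\max|T_{j,k}|,\qquad \Psi=\Bigl(n^2+\sum|T_{j,k}|^2\Bigr)^{1/2}.$$

If $y_{j+k}=y_{j+1}^{-1}$ with $1\le k\le\ell$, then $k\ge3$ and
$T_{j,k}=\zeta^2T_{j+1,k-2}$. So $\Theta$ is attained at a pair with
$y_{j+k}\ne y_{j+1}^{-1}$. Fix any such pair, and let $A=A_{j,k}$ and
$y=y_{j+1}$. All words in $A$ are anchored, and the sign of a cut depends
only on its position modulo $\ell$. Thus (\ref{loop}) becomes
\begin{equation}
\label{quadratic}
\delta(A)=nT_{j,k}+\sum_{i\bmod\ell}c_iT_{j,i}T_{j+i,k-i}+Q,
\end{equation}
where $c_i\in\{0,\pm1\}$ and $Q$ collects the twisted terms. It is a bounded
combination of traces with at most two resolvent factors.

We have $\Vert R_z\Vert\le1/t$ and
$\Vert R_z\Vert_2^2=\tr K_z/(1-|z|^2)=O(\Psi/t)$. Hence $Q=O(\Psi/t)$. The
derivatives under $D_A$ of the $T$'s, their conjugates and $\Psi$ are
$O(\Psi/t^2)$, and those of $Q$ and $\bar Q$ are $O(\Psi/t^3)$. Since
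$1/t\le n\le\Psi$, the function $Y=\delta(A)/\Psi$ is $O(\Psi)$, while $D_AY$
and $D_A\bar Y$ are $O(\Psi/t^2)$. By (\ref{ibp}),
$$\E|Y|^{2p}=-\E D_A\bigl(\Psi^{-1}Y^{p-1}\bar Y^p\bigr)
=O_p(t^{-2})\,\E|Y|^{2p-2}.$$
So $Y\prec1/t$. For any $0<\e<\omega$, outside an event of probability
$O(n^{-D})$, we get
$$n\Theta\le C\bigl(\Theta^2+n^\e(n+\Theta)/t\bigr)$$
for all $\zeta$ under consideration. As $n^\e/t=o(n)$, this excludes the
value $\Theta=n/(2C)$. Now $\Theta$ is continuous in $\zeta$ and vanishes at
$0$. Hence $\Theta<n/(2C)$ throughout, and so $\Theta=O(n^\e/t)$.

Taking $j=0$ gives the claim for non-empty prefixes, including $w$. The other
elements of $W$ follow by Lemma~\ref{short}. Finally, $\tr K_z\prec n$, and
the Poisson kernel is at least a constant times $1/\eta$ on the arc of length
$\eta$ centered at $\bar z/|z|$.
\end{proof}

\begin{defn}
A \emph{chain of length $k\ge1$} is a product $R_1h_1\cdots R_kh_k$, where
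each $R_i$ is $R_z$ or $R_z^*$ for some $|z|=1-\eta$, and the
\emph{junctions} $h_i$ are fixed elements of $F$. It has \emph{type} $(k,m)$
if at least $m$ junctions are transverse.
\end{defn}

The complex conjugate of the trace of a chain is the trace of a chain of the
same type. Let $\Pi_I$ be the spectral projection of $g$ for an arc $I$. For
$\sqrt{N\eta}\le\kappa\le\sqrt N$, let $\mathrm H(\kappa)$ be the statement
that
$$\Vert\Pi_Ih\Pi_J\Vert_2\prec\kappa$$
for each transverse $h$, simultaneously for all arcs $I,J$ of length at most
$\eta$. Proposition~\ref{local} gives $\mathrm H(\sqrt N)$.

\begin{prop}
\label{improve}
Assume $\mathrm H(\kappa)$. If $k\in\{1,2\}$ and $A$ is a chain of type
$(k,k)$, then $\tro A\prec N^{-1/2}(\kappa/\eta)^k$.
\end{prop}

\begin{proof}
We prove the case $k=1$ first. When $k=2$ we may therefore use, along with
Proposition~\ref{local}, that
\begin{equation}
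\label{one}
\tro(R_1h)\prec
\begin{cases}
\eta^{-1}&\text{for all }h,\\
N^{-1/2}\kappa/\eta&\text{for transverse }h.
\end{cases}
\end{equation}

\emph{Step 1: bounds for arbitrary chains.} Put
$$B(j,m)=\eta^{-j}\kappa^mN^{\max(0,\,1-m/2)}.$$
Raising $m$ by one multiplies $B$ by at least $\kappa/\sqrt N\ge\sqrt\eta$, so
\begin{equation}
\label{trade}
B(j,m-i)\le B(j+1,m)\qquad(0\le i\le\min(2,m)).
\end{equation}
We claim that every chain $X$ of type $(j,m)$ satisfies
\begin{equation}
\label{chain}
\tr X\prec B(j,m),\qquad D_A\tr X\prec B(j+k+1,m+k).
\end{equation}

Partition the circle into arcs $I$ of length between $\eta/2$ and $\eta$, and
expand each resolvent as $\sum_IR_i\Pi_I$. We have
$\sum_I\Vert R_i\Pi_I\Vert=O(\eta^{-1}\log n)$. A block $\Pi_Ih_i\Pi_J$ has
operator norm at most $1$ and rank $\prec N$, and its Hilbert--Schmidt norm
is $\prec\kappa$ if $h_i$ is transverse. H\"older's inequality gives the
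first bound.

The derivative $D_A\tr X$ is obtained by inserting $A=R_1h_1\cdots R_kh_k$ or
$A^\dagger$ at a cut of $X$. A cut in a resolvent doubles that resolvent and
involves a factorization $w^{\pm1}=w'w''$. Inserting $A$ there replaces $h_k$
by the two junctions $w'$ and $h_kw''$. At least one of these is transverse,
since $w'\in W$ implies $w''\in W$. For $A^\dagger$ the junctions are
$w'h_k^{-1}$ and $w''$, and the same applies. So the result has type
$(j+k+1,m+k)$. A cut in a junction gives length $j+k$ and loses at most two
of the $m+k$ transverse junctions. By (\ref{trade}), the second bound follows.

We also note that the first bound holds for $\tro X$ if $j=1$, or if $j=2$
and $m\ge1$. Indeed, $\tau(X)=0$ for type $(1,1)$. In the other cases
$|\tau(X)|\le1$, by (\ref{malnormal}) when $j=2$, and $n\le B(j,m)$.

\emph{Step 2: anchoring.} Taking the complex conjugate if necessary, assume
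that $R_1$ is a series in positive powers of $w$. Let $h$ be transverse and
$i,i'\in\{\pm1\}$. For large $j$, the reduced form of $w^{ij}hw^{i'j}$ begins
with $w^i$ and ends with $w^{i'}$. Otherwise $w$ and $hwh^{-1}$ would fix a
common end of the Cayley tree, and would commute.

Remove the first $2j$ terms from each resolvent of $A$, and absorb $j$ of the
resulting factors $w^{\pm1}$ into each of the two cyclically adjacent
junctions. The removed terms contribute $\prec1$ to $\tro A$ if $k=1$, and
$\prec\eta^{-1}$ if $k=2$. Both amounts are within the desired bound. We may
thus assume that every word in $A$ begins and ends with $w$, and so is
anchored.

\emph{Step 3: the divergence.} Put $\Xi=\sqrt N\,\eta^{-k-1}\kappa^k$, so that
$$B(k+1,k)\le\Xi,\qquad B(2k+2,2k)=\Xi^2/N.$$
We claim that $\delta(A)\prec\Xi$. By (\ref{ibp}),
$$\E|\delta(A)|^{2p}\le p\,\E\Bigl[|\delta(A)|^{2p-2}
\bigl(|D_A\delta(A)|+|D_A\overline{\delta(A)}|\bigr)\Bigr].$$
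All these functions are bounded by powers of $n$. By H\"older's inequality,
it suffices to show that $D_A$ of each term of (\ref{loop0}), and of its
conjugate, is $\prec\Xi^2$. Conjugation preserves types, and there are four
kinds of terms.

(a) A cut in a resolvent gives $\tr X'\tr X''$. The junction $h_k$ is
replaced by $w'$ and $h_kw''$, so $X'$ and $X''$ have types $(j',m')$ and
$(j'',m'')$ with $j'+j''=k+1$ and $m'+m''=k$. In either order,
$$B(j'+k+1,m'+k)\,B(j'',m'')\le N\eta^{-2k-2}\kappa^{2k}=\Xi^2.$$

(b) For $k=2$, a cut in $h_1$ gives two chains of length one. The derivative
is $\prec B(4,2)B(1,0)=N\eta^{-5}\kappa^2\le\Xi^2$.

(c) A cut $h_k=h'h''$ gives $\tr X'\tr h''$, with $X'$ of type $(k,k-1)$. If
$h''=1$, this is $n\tr A$, with derivative $\prec nB(2k+1,2k)=\Xi^2$.
Otherwise $\tr h''\prec1$, and $D_A\tr h''$ is a combination of traces of
type $(k,k-1)$. The derivative is then
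$\prec B(2k+1,2k-1)+B(k,k-1)^2$, which is $O(\Xi^2)$ by (\ref{trade}).

(d) A twisted term is the trace of one chain. For a cut in a resolvent, the
new junctions are $w'h_k^{-1}$ and $(w'')^{-1}$, so the type is $(k+1,k)$.
Otherwise the type is $(k,0)$. By (\ref{trade}) and (\ref{chain}), the term
is $\prec\Xi$ and its derivative is $\prec\Xi^2$.

\emph{Step 4: conclusion.} The desired bound is $\Xi/n$. By (\ref{loop}) and
Step~3, it remains to show that the products (a), (b) and (c) are $\prec\Xi$
when $\tr$ is replaced by $\tro$. For (c) the bound is $B(k,k-1)\le\Xi$, and
for (b) it is $\eta^{-2}\le\Xi$.

For (a) with $k=1$, the product is $\tro(R_1w')\tro(R_1h_1w'')$, and $w'$ is
a prefix of $w$. If $h_1w''$ is transverse, apply Proposition~\ref{local} to
the first factor. Otherwise apply it to the second. The remaining factor has
type $(1,1)$, so the product is $\prec\eta^{-1}B(1,1)=\Xi$.

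For (a) with $k=2$, the types are $(2,2)$ and $(1,0)$, or $(2,1)$ and
$(1,1)$. By Step~1 and (\ref{one}), the product is
$\prec\eta^{-3}\kappa^2\le\Xi$ in both cases.
\end{proof}

\begin{thm}
\label{meso}
Let $h$ be transverse and $|z|=|z'|=1-\eta$. Then each of
$$\tr K_z-n,\quad \sqrt n\,\tr(K_zh),\quad
\tr(K_zhK_{z'}h^{-1})-n,\quad \tr(K_zhK_{z'}h)$$
is $\prec nN^{-1/2}$.
\end{thm}

\begin{proof}
By (\ref{malnormal}), $\tau(K_zhK_{z'}h^{-1})=1$. Also
$\tau(K_zhK_{z'}h)=0$, since $w^ihw^jh=1$ would give $(hw^j)^2\in W$ and
hence $h\in W$. Under $\mathrm H(\kappa)$, Proposition~\ref{improve} and
(\ref{one}) therefore bound the last two quantities by
$N^{-1/2}(\kappa/\eta)^2$. For suitable $z,z'$, positivity of the Poisson
kernel gives
\begin{equation}
\label{positivity}
\Vert\Pi_Ih\Pi_J\Vert_2^2=O\bigl(\eta^2\tr(K_zhK_{z'}h^{-1})\bigr),
\end{equation}
and the right side is $\prec N\eta+N^{-1/2}\kappa^2$. So $\mathrm H(\kappa)$
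implies $\mathrm H(\max(\sqrt{N\eta},N^{-1/4}\kappa))$. Starting from
$\sqrt N$, we reach $\mathrm H(\sqrt{N\eta})$ in $O(1/\omega)$ steps. For
this value $\kappa/\eta=\sqrt n$, and all four bounds follow.
\end{proof}

\section{Fibers of the Word Map}

From now on $G$ is $\SU(n)$, $\Spin(n)$ or $\Sp(n/2)$. Our aim is to show
that $\Ad h$ nearly averages to zero over a typical fiber of the word map.
Proposition~\ref{adjoint} and Theorem~\ref{meso} hold for these groups. For
$\SU(n)$ this is because multiplying the $x_i$ by unit scalars changes
neither the norm in the proposition nor the suprema, over $z$ and $z'$, of
the absolute values in the theorem.

Let $\cH$ be the set of transverse subwords of $w$ and $w^{-1}$. Since $w$ is
anchored, there is a set $\cU\subset\cH$ of prefixes such that
\begin{equation}
\label{L}
LE:=(\partial_Eg)g^{-1}=E+\sum_{u\in\cU}\pm\,uEu^{-1}.
\end{equation}

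We first discard the exceptional tuples. Fix a small $\e>0$. Consider the
estimates of Proposition~\ref{adjoint} and Theorem~\ref{meso} for all
$h\in\cH$, $\omega\in\{3\e,1/110\}$ and $z,z'$. Let $n^\e\Phi$ be the largest
ratio of the absolute value of a quantity to its stated bound. Then $\Phi$ is
an $n^{O(1)}$-Lipschitz function on $G^d$, invariant under simultaneous
conjugation, and $\Phi<1$ with probability $1-O(n^{-D})$ for every $D$. Put
$$\cG=\{\Phi\le2\},\qquad\chi=\max(0,\min(1,2-\Phi)),$$
and let $\nu$ be the probability measure with density proportional to
$\chi^2$. It is within $O(n^{-D})$ of Haar measure. Applying (\ref{ibp}) to
$\chi^2f$ gives
\begin{equation}
\label{ibpnu}
\bigl|\En[\partial_Af+f\dv A]\bigr|\le\En\bigl[\xi\,|f|\,\Vert A\Vert_2\bigr],
\qquad\En\xi^2=O(n^{-D}),
\end{equation}
where $\xi=2|\nabla\chi|/\chi$. The same holds for vector fields which move
all $d$ variables.

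We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le n^{C\e}Y$ on $\cG$ for
large $n$, with $C$ absolute. The estimates for $\omega=3\e$, together with
(\ref{positivity}), show that an arc of length $t\ge1/n$ contains
$\lesssim nt$ eigenvalues of $g$, and that
\begin{equation}
\label{entries}
h_{ab}\lesssim n^{-1/2}\qquad(h\in\cH)
\end{equation}
in every orthonormal eigenbasis of $g$. Henceforth $N=n^{1/110}$ and
$\eta=N/n$.

For a function $f$ on $G$, let $\nabla_Ef$ be its derivative under
$g\mapsto e^{tE}g$.

\begin{lemma}
\label{regular}
Under $\nu$, the law of $g$ has a bounded density. For smooth $f$ and a unit
vector $E\in\fg$, we have $|\En(\nabla_Ef)(g)|\le n^{O(1)}\Vert f\Vert_\infty$.
\end{lemma}

\begin{proof}
Regard the differential of the word map as a map $J\colon\fg^d\to\fg$. We
claim that $JJ^*\ge n^{-2}$ on $\cG$. If not, then $\Vert J^*Z\Vert_2<1/n$
for some unit vector $Z$. Simultaneous conjugation shows that $J$ sends
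$(X-x_iXx_i^{-1})_i$ to $X-gXg^{-1}$. It follows that
$\Vert gZg^{-1}-Z\Vert_2=O(1/n)$, so $\cA Z$ and $\cA^*Z$ are within $O(M/n)$
of $Z$. By (\ref{L}) and Proposition~\ref{adjoint},
$\langle LZ,Z\rangle=1+o(1)$. But $LZ=J(Z,0,\dots,0)$, so
$|\langle LZ,Z\rangle|<1/n$. This proves the claim.

Thus the word map is a submersion along the compact set $\cG$, which gives
the first assertion. For the second, apply (\ref{ibpnu}) to the field
$J^*(JJ^*)^{-1}E$. It lifts $\nabla_E$, and its norm and divergence are at
most $n^{O(1)}$.
\end{proof}

Let $T$ be the standard maximal torus, with Lie algebra $\ft$. It acts
diagonally on $\C^n$, with distinct weights $\mu_1,\dots,\mu_n$. We identify
weights and roots with vectors in $\ft$. If $s\ne0$, define $a^*$ by
$\mu_{a^*}=-\mu_a$; the matrix units then satisfy
$E_{ab}^\dagger=\pm E_{b^*a^*}$. If $s=0$, put $a^*=a$. Let $\pi$ be the
orthogonal projection of $M_n(\C)$ onto $\fg_\C$. For a root
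$\alpha=\mu_a-\mu_b$, let $E_\alpha$ be a unit vector proportional to
$\pi(E_{ab})$, and let $H_j=\pi(E_{jj})$. We call these vectors \emph{basic}.
We have $X=\sum_j\langle X,H_j\rangle H_j$ on $\ft_\C$, and the absolute
values of the entries of a basic vector sum to at most $2$.

By Lemma~\ref{regular}, $g$ is almost surely regular. Thus
$g=k\exp(\theta)k^{-1}$, with $\theta$ in the open fundamental alcove, and
both $\theta$ and $kT$ depend smoothly on $g$. \emph{We write all matrices in
the moving basis given by the columns of $k$.} When differentiating at a
point, we choose $k$ locally so that $k^{-1}dk$ is orthogonal to $\ft$ at
that point. Put
\begin{gather*}
\lambda_a=e^{i\mu_a(\theta)},\qquad d_\alpha=1-e^{i\alpha(\theta)},\\
V=\sum_{\alpha>0}\cot\frac{\alpha(\theta)}2\;\alpha,\qquad
S=\sum_{\alpha>0}\Vert\alpha\Vert_2^2\,\csc^2\frac{\alpha(\theta)}2,\\
\sigma_a=1+\frac1n\sum_{b\,:\,\mu_a-\mu_b\text{ a root}}
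\frac1{|\lambda_a-\lambda_b|},\qquad
\sigma=\Bigl(\frac1n\sum_a\sigma_a^2\Bigr)^{1/2}.
\end{gather*}
Let $\rho$ be half the sum of the positive roots. The Weyl denominator has
logarithmic gradient $V/2$, and is an eigenfunction of the Laplacian of $\ft$
with eigenvalue $-\Vert\rho\Vert_2^2$. This says that
\begin{equation}
\label{weyl}
\Vert V\Vert_2^2=S-4\Vert\rho\Vert_2^2,\qquad\text{where }
\Vert\rho\Vert_2^2\asymp n^3.
\end{equation}
The terms of $\sigma_a$ with $|\lambda_a-\lambda_b|\ge1/n$ contribute
$\lesssim1$, and there are $\lesssim1$ others. Hence
$\sum\sigma_a^2\lesssim n+S/n^2$, and so
\begin{equation}
\label{sigma}
\sigma^2\lesssim S/n^3.
\end{equation}

Let $\Gamma$ be the compression of $L$ to $\ft$. Since $\cA$ and $\cA^*$ fix
$\ft$ pointwise, $\Vert\Gamma-1\Vert=o(1)$ on $\cG$. Differentiating
$g=k\exp(\theta)k^{-1}$, we find that $\partial_E\theta$ is the projection of
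$LE$ to $\ft_\C$, and that
$$\Omega(E):=k^{-1}\partial_Ek=\sum_\alpha d_\alpha^{-1}
\langle LE,E_\alpha\rangle E_\alpha.$$

\begin{lemma}
\label{frame}
Let $h\in\cH$. Then
\begin{align*}
\partial_{E_\alpha}(h_{ab})&=-d_\alpha^{-1}[E_\alpha,h]_{ab}
 +\tO\bigl(n^{-1/2}(\sigma_a+\sigma_b)\bigr),\\
\partial_{H_j}(h_{ab})&=\tO\bigl(n^{-1/2}(\sigma_a+\sigma_b)\bigr).
\end{align*}
The fields which are constant in the moving basis satisfy
\begin{align*}
\dv Y&=\langle Y,V\rangle+\tO(\sqrt n\,\sigma\Vert Y\Vert_2)
 &&(Y\in\ft_\C),\\
\dv E_\alpha&=\tO(\sigma_a+\sigma_b)&&(\alpha=\mu_a-\mu_b).
\end{align*}
\end{lemma}

\begin{proof}
We have $\partial_E(h_{ab})=(\partial_Eh)_{ab}-[\Omega(E),h]_{ab}$. In every
cut of $h$, at least one factor belongs to $\cH$. So (\ref{entries}) gives
$(\partial_Eh)_{ab}\lesssim n^{-1/2}$ for basic $E$. It also gives
$\langle(L-1)E,E_\beta\rangle\lesssim1/n$ for all roots $\beta$. Thus
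$\Omega(E_\alpha)-d_\alpha^{-1}E_\alpha$ and $\Omega(H_j)$ have absolute sums
$\lesssim\sigma_a$ along row $a$ and along column $a$. The first two formulas
follow.

For a constant field $Y$, the divergence is the trace of
$E\mapsto[\Omega(E),Y]$, which is
$$\sum_\beta d_\beta^{-1}\langle L[E_\beta,Y],E_\beta\rangle.$$
If $Y\in\ft_\C$, then $[E_\beta,Y]=-i\beta(Y)E_\beta$. Since
$2d_\beta^{-1}=1+i\cot(\beta(\theta)/2)$, the identity term of $L$
contributes $\langle Y,V\rangle$. The other terms contribute
$\lesssim\sum_a|Y_{aa}|\sigma_a$. If $Y=E_\alpha$, the identity term
contributes nothing. The others contribute $\lesssim(n|d_\beta|)^{-1}$ for
each root $\beta$ involving one of the indices $a,b,a^*,b^*$, and
$\sigma_{a^*}=\sigma_a$.
\end{proof}

The small denominators are controlled by the following form of eigenvalue
repulsion.

\begin{prop}
\label{repulsion}
We have $\En S=O(n^3)$, and hence $\En\sigma^2\lesssim1$.
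\end{prop}

\begin{proof}
Regard $V$ as a vector field in the moving basis. Its derivative with respect
to $\theta$ is negative semidefinite, with trace $-S/2$. Also
$\partial_Y\theta=\Gamma Y$ for $Y\in\ft$. By Lemma~\ref{frame},
(\ref{weyl}) and (\ref{sigma}),
$$\dv V\ge\Vert V\Vert_2^2-o(S)-\Vert\Gamma\Vert S/2\ge S/3-O(n^3).$$

We may use (\ref{ibpnu}) in spite of the singularities of $V$. Indeed, by
Lemma~\ref{regular} and the Weyl integration formula, the set where
$\min|d_\alpha|<2t$ has measure $O_n(t^3)$. So $S$ is integrable. Cutting off
$V$ between $\min|d_\alpha|=t$ and $\min|d_\alpha|=2t$ introduces an error
$O_n(t^{-2}\cdot t^3)$, which tends to $0$ with $t$. We obtain
$\En S\le O(n^3)+3\,\En[\xi\sqrt S]$, and Cauchy--Schwarz completes the proof.
\end{proof}

Fix $h\in\cH$, and let $Q$ be one of the three matrices with entries
\begin{equation}
\label{Q}
Q_{ab}=h_{ab}(h^{-1})_{ba}-\tfrac1n,\qquad h_{ab}h_{ba},\qquad
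h_{aa}(h^{-1})_{bb}.
\end{equation}
These entries do not depend on the choice of $k$, and they are $\lesssim1/n$.
Write $\widehat Q=\En[Q\mid\theta]$ and $X=(\Gamma^*)^{-1}V\in\ft$. The next
proposition is the main step. It says that the rows of $\widehat Q$ which
belong to nearby eigenvalues almost agree.

\begin{prop}
\label{exchange}
If $\{a,a^*\}$, $\{b,b^*\}$ and $\{c,c^*\}$ are pairwise disjoint, then
$\widehat Q_{ab}-\widehat Q_{cb}\lesssim
|\lambda_a-\lambda_c|\,\En[r_{abc}\mid\theta]$, where
$$r_{abc}=\frac1n\sum_{u\in\cU}|(u^{-1}Xu)_{ac}|
+\frac{\sigma_a+\sigma_b+\sigma_c+\sigma}{\sqrt n}+\xi.$$
\end{prop}

\begin{proof}
Put $\sigma_*=\sigma_a+\sigma_b+\sigma_c+\sigma$. In the three cases, let
$$Z=hE_{bb}h^{-1},\qquad hE_{bb}h,\qquad(h^{-1})_{bb}\,h.$$
Then $Z_{aa}-Z_{cc}=Q_{ab}-Q_{cb}$, and every entry of $Z$ is a product of
two entries of $h^{\pm1}$. The weight $\alpha=\mu_a-\mu_c$ is a root, and the
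field $A_0=Z_{ac}E_\alpha$ does not depend on the choice of $k$. Let $q$ be
the $(a,c)$ entry of $E_\alpha$, so that $|q|\ge2^{-1/2}$. By the hypothesis
on the indices, $E_\alpha$ commutes with $E_{bb}$, and
$[E_\alpha,Z]_{ac}=q(Z_{cc}-Z_{aa})$. Lemma~\ref{frame} now gives
\begin{equation}
\label{divA0}
\dv A_0=q\,d_\alpha^{-1}(Q_{ab}-Q_{cb})+\tO(\sigma_*/n).
\end{equation}

We correct $A_0$ so that it preserves $\theta$. Let $y$ be the projection of
$LA_0$ to $\ft_\C$, and put
$$Y=\Gamma^{-1}y,\qquad A=A_0-Y.$$
Then $\partial_A\theta=0$. The vector $y$ is the image under $\pi$ of the
diagonal matrix with entries
$$Z_{ac}\sum_{u\in\cU}\pm(uE_\alpha u^{-1})_{ii}.$$
The $i$th of these is $\lesssim n^{-2}$, and by Lemma~\ref{frame} its
derivative along $H_j$ is $\lesssim n^{-2}(\sigma_*+\sigma_i)$. Similarly,
$\Gamma-1$ acts on diagonal entries through the matrix
$(\sum_u\pm|u_{ii'}|^2)_{i,i'}$, followed by $\pi$. The derivatives of its
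entries along $H_j$ are $\lesssim(\sigma_i+\sigma_{i'})/n$. Differentiating
coordinates in the moving basis, we get
$$\Vert Y\Vert_2\lesssim n^{-3/2},\qquad
\Vert\partial_{H_j}y\Vert_2\lesssim n^{-3/2}\sigma_*,\qquad
\Vert\partial_{H_j}\Gamma\Vert\lesssim\sigma,$$
and so $\Vert\partial_{H_j}Y\Vert_2\lesssim n^{-3/2}\sigma_*$. The divergence
of $Y$ is that of the corresponding constant field plus
$\sum_j\langle\partial_{H_j}Y,H_j\rangle$. Therefore
\begin{equation}
\label{divY}
\dv Y=\langle Y,V\rangle+\tO(n^{-1/2}\sigma_*).
\end{equation}
Moreover,
$$\langle Y,V\rangle=\langle y,X\rangle
=Z_{ac}\sum_u\pm\langle E_\alpha,u^{-1}Xu\rangle
\lesssim\frac1n\sum_u|(u^{-1}Xu)_{ac}|.$$

Apply (\ref{ibpnu}) to $A$ and $f(\theta)$, where $f$ is smooth with compact
support in the open alcove. Since $\partial_Af(\theta)=0$ and
$\Vert A\Vert_2\le1$, we obtain
$|\En[\dv A\mid\theta]|\le\En[\xi\mid\theta]$. As $d_\alpha$ is a function of
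$\theta$ of absolute value $|\lambda_a-\lambda_c|$, the proposition follows
from (\ref{divA0}) and (\ref{divY}).
\end{proof}

\begin{thm}
\label{fiber}
For $h\in\cH$, the Hilbert--Schmidt norm of the operator $\En[\Ad h\mid g]$
on $\fg_\C$ has expectation $\lesssim n^{-1/440}$.
\end{thm}

\begin{proof}
Let $|Q|_1$ denote the sum of the absolute values of the entries of $Q$. We
first prove that
\begin{equation}
\label{l1}
\En|\widehat Q|_1\lesssim nN^{-1/2}.
\end{equation}
Put $z_a=(1-\eta)\bar\lambda_a$, and define a matrix $p$, depending only on
$\theta$, by
$$p_{ac}=\frac{(K_{z_a})_{cc}}{\tr K_{z_a}}\asymp
\frac{\eta}{n(\eta^2+|\lambda_a-\lambda_c|^2)}.$$
Its row sums are $1$, its column sums are $O(1)$, and its entries are
$O(1/N)$. By Theorem~\ref{meso}, every entry of $pQp^{\mathsf T}$ is
$\lesssim n^{-1}N^{-1/2}$. The same is then true of
$p\widehat Qp^{\mathsf T}$.

Next we bound $|\widehat Q-p\widehat Q|_1$ by
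$\sum_{a,b,c}p_{ac}|\widehat Q_{ab}-\widehat Q_{cb}|$. The triples excluded
from Proposition~\ref{exchange} contribute $\lesssim n/N$. For the others, put
$$q_{ac}=p_{ac}|\lambda_a-\lambda_c|
=O\bigl(n^{-1}\min(1,\eta/|\lambda_a-\lambda_c|)\bigr).$$
The row and column sums of this matrix are $\lesssim\eta$, and so
$\sum q_{ac}^2\lesssim\eta$.

Call $(a,c)$ near if $|\lambda_a-\lambda_c|\le1/(2M)$. The operator $\cA$
fixes $X$, and it multiplies each near entry of a matrix by a number of
absolute value at least $1/2$. So Proposition~\ref{adjoint} gives
$$\sum_{(a,c)\text{ near}}|(u^{-1}Xu)_{ac}|^2
\le4\Vert\cA(\Ad u^{-1})\cA X\Vert_2^2\lesssim S/N^2.$$
Over the remaining pairs, $\sum q_{ac}^2=O(\eta^2M^2)=O(\eta/N^2)$, while
$\Vert u^{-1}Xu\Vert_2^2=O(S)$. Applying Cauchy--Schwarz to each part, we get
$$\sum_{a,b,c}q_{ac}r_{abc}\lesssim
\frac{\sqrt{\eta S}}N+n^{3/2}\eta\,\sigma+n^2\xi.$$
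By Proposition~\ref{repulsion}, the expectation of the right side is
$\lesssim nN^{-1/2}+N\sqrt n$. Thus
$\En|\widehat Q-p\widehat Q|_1\lesssim nN^{-1/2}$.

The transpose of $Q$ is again of the form (\ref{Q}), for $h$ or $h^{-1}$. So
the same bound holds for $\widehat Q-\widehat Qp^{\mathsf T}$, and (\ref{l1})
follows from
$$\widehat Q=(\widehat Q-p\widehat Q)
+p(\widehat Q-\widehat Qp^{\mathsf T})+p\widehat Qp^{\mathsf T}.$$
As the entries of $\widehat Q$ are $\lesssim1/n$, we deduce that
$\En\Vert\widehat Q\Vert_2^2\lesssim N^{-1/2}=n^{-1/220}$.

Finally, $\Ad h$ is the restriction to $\fg_\C$ of the operator
$E\mapsto hEh^{-1}-n^{-1}(\tr E)1$ on $M_n(\C)$. The coefficient of $E_{ab}$
in $hE_{ij}h^{-1}$ is $h_{ai}(h^{-1})_{jb}$. The conditional law given $g$ is
invariant under the centralizer of $g$. So this coefficient has conditional
mean zero unless $\mu_a+\mu_j=\mu_b+\mu_i$. The solutions are
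$(a,i)=(b,j)$; $(i,j)=(b^*,a^*)$ with $s\ne0$; and $(a,b)=(i,j)$. Up to sign,
they give the three expressions in (\ref{Q}); for the second, use
$h^{-1}=h^\dagger$. These expressions are invariant under simultaneous
conjugation, so conditioning on $g$ is the same as conditioning on $\theta$.
The squared norm in the theorem is therefore at most the sum of the three
quantities $\Vert\widehat Q\Vert_2^2$.
\end{proof}

\section{The Main Theorem}

By the reduction made in \S2, Theorem~\ref{main} is a consequence of the
following statement.

\begin{thm}
\label{main-precise}
Let $w\ne1$ be a word which is not a proper power, and let $G$ be $\SU(n)$,
$\Spin(n)$ or $\Sp(n/2)$. For every $c<1/440$, we have
$\Vert P_{w,G}-\mu_G\Vert_1=O_{w,c}(n^{-c})$.
\end{thm}

Let $E_1,E_2,\dots$ be an orthonormal basis of $\fg$. Put
$\nabla_i=\nabla_{E_i}$ and $\Delta=\sum\nabla_i^2$. We recall a standard
estimate whose constants do not depend on the dimension.

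\begin{lemma}
\label{heat}
If $f$ is real and smooth, $|f|\le1$ and $f_t=e^{t\Delta}f$, then
$$\sum_i(\nabla_if_t)^2\le\frac1{2t},\qquad
\sum_{i,j}(\nabla_j\nabla_if_t)^2\le\frac1{t^2}.$$
\end{lemma}

\begin{proof}
The $\nabla_i$ commute with $\Delta$. For any real smooth $f$, Jensen's
inequality thus gives
$$e^{t\Delta}(f^2)-f_t^2=2\int_0^te^{t'\Delta}|\nabla f_{t-t'}|^2\,dt'
\ge2t|\nabla f_t|^2.$$
This proves the first bound. For the second, apply it with time $t/2$ to each
$\nabla_if_{t/2}$, and sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-precise}]
Let $f$ be as in the lemma, and put $\phi(t)=\En f_t(g)$. As $\nu$ is within
$O(n^{-D})$ of Haar measure, it suffices to bound $\phi(0)-\int f\,d\mu_G$
uniformly in $f$.

For small $t$, apply Lemma~\ref{regular} to each $\nabla_if_t$. This gives
$$|\phi'(t)|=|\En(\Delta f_t)(g)|\le n^{O(1)}t^{-1/2}.$$
So $|\phi(t_0)-\phi(0)|\le1/n$ for $t_0=n^{-C}$, where $C$ is a sufficiently
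large constant. For $t_1=n^3$, Lemma~\ref{heat} and the bound $O(\sqrt n)$
for the diameter of $G$ give $\phi(t_1)=\int f\,d\mu_G+O(1/n)$.

For $t_0\le t\le t_1$, consider the field $A=\sum_i(\nabla_if_t)(g)E_i$. By
(\ref{L}),
$$\dv A=(\Delta f_t)(g)+\sum_{u\in\cU}\pm\sum_{i,j}
\langle uE_iu^{-1},E_j\rangle\,(\nabla_j\nabla_if_t)(g).$$
By (\ref{ibpnu}), $\En\dv A=O(n^{-D}t^{-1/2})$. In the double sum we may
condition on $g$ before applying Cauchy--Schwarz. Theorem~\ref{fiber} and
Lemma~\ref{heat} then give $\phi'(t)\lesssim n^{-1/440}/t$. Hence
$$\phi(t_1)-\phi(t_0)\lesssim n^{-1/440}\log n.$$
Since $\e$ may be taken arbitrarily small, the theorem follows.
\end{proof}

\section{Unitary Groups and Proper Powers}

It remains to prove the two supplements stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cue}]
Write the Haar elements of $\U(n)$ as $\zeta_ix_i$, where the $\zeta_i$ are
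uniform on the unit circle, the $x_i$ are Haar elements of $\SU(n)$, and all
are independent. The value of the word is
$w(\zeta_1,\dots,\zeta_d)\,w(x_1,\dots,x_d)$. The first factor equals $1$ if
$w\in[F,F]$ and is uniform otherwise. Theorem~\ref{main} applies to the
second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{powers}]
Apply Theorem~\ref{main} to $v$, and push both measures forward by the $m$th
power map. This gives the first assertion.

The law of $|\tr\gamma|$, for $\gamma\in F$, is the same on $\SU(n)$ as on
$\U(n)$. By Lemma~\ref{short}, the mean of $|\tr|^2$ tends to $m$ under
$P_{w,\SU(n)}$ and to $1$ under $\mu_{\SU(n)}$. The mean of $|\tr|^4$ is
bounded under both measures. By Cauchy--Schwarz,
$$m-1-o(1)=O\bigl(\Vert P_{w,\SU(n)}-\mu_{\SU(n)}\Vert_1^{1/2}\bigr),$$
so this distance is bounded away from zero for large $n$.
\end{proof}

\begin{thebibliography}{LySc}

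\bibitem[AG]{AG} N. Avni and I. Glazer, On the Fourier coefficients of word
maps on unitary groups, \emph{Compos. Math.} \textbf{161} (2025).

\bibitem[AGL]{AGL} N. Avni, I. Glazer and M. Larsen, Fourier and small ball
estimates for word maps on unitary groups, arXiv:2402.11108.

\bibitem[BB]{BB} G. Ben Arous and P. Bourgade, Extreme gaps between
eigenvalues of random matrices, \emph{Ann. Probab.} \textbf{41} (2013).

\bibitem[BC]{BC} C. Bordenave and B. Collins, Strong asymptotic freeness for
independent uniform variables on compact groups associated to nontrivial
representations, \emph{Invent. Math.} \textbf{237} (2024).

\bibitem[BY]{BY} P. Bourgade and H.-T. Yau, The eigenvector moment flow and
local quantum unique ergodicity, \emph{Comm. Math. Phys.} \textbf{350} (2017).

\bibitem[Ch]{Mix} \emph{Character estimates in compact Lie groups and
$L^q$-mixing of word measures}, preprint, arXiv:2612.09211.

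\bibitem[CES]{CES} G. Cipolloni, L. Erd\H os and D. Schr\"oder, Eigenstate
thermalization hypothesis for Wigner matrices, \emph{Comm. Math. Phys.}
\textbf{388} (2021).

\bibitem[Fu]{Fu} J. Fulman, Stein's method, heat kernel, and traces of powers
of elements of compact Lie groups, \emph{Electron. J. Probab.} \textbf{17}
(2012).

\bibitem[GS]{GS} S. Garion and A. Shalev, Commutator maps, measure
preservation, and $T$-systems, \emph{Trans. Amer. Math. Soc.} \textbf{361}
(2009).

\bibitem[Ha]{Ha} M. B. Hastings, Random unitaries give quantum expanders,
\emph{Phys. Rev. A} \textbf{76} (2007).

\bibitem[KS]{KS} J. P. Keating and N. C. Snaith, Random matrix theory and
$\zeta(1/2+it)$, \emph{Comm. Math. Phys.} \textbf{214} (2000).

\bibitem[LS]{LS} M. Larsen and A. Shalev, On the distribution of values of
certain word maps, arXiv:1308.1286.

\bibitem[LST]{LST} M. Larsen, A. Shalev and P. H. Tiep, Probabilistic Waring
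problems for finite simple groups, \emph{Ann. of Math.} \textbf{190} (2019).

\bibitem[LNP]{LNP} M. Ledoux, I. Nourdin and G. Peccati, Stein's method,
logarithmic Sobolev and transport inequalities, \emph{Geom. Funct. Anal.}
\textbf{25} (2015).

\bibitem[LyS]{LyS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial Group
Theory}, Springer, 1977.

\bibitem[LySc]{LySc} R. C. Lyndon and M. P. Sch\"utzenberger, The equation
$a^M=b^Nc^P$ in a free group, \emph{Michigan Math. J.} \textbf{9} (1962).

\bibitem[MP]{MP} M. Magee and D. Puder, Matrix group integrals, surfaces, and
mapping class groups I: $\U(n)$, \emph{Invent. Math.} \textbf{218} (2019).

\bibitem[Me]{Me} E. Meckes, \emph{The Random Matrix Theory of the Classical
Compact Groups}, Cambridge University Press, 2019.

\bibitem[MSS]{MSS} J. Mingo, P. \'Sniady and R. Speicher, Second order
freeness and fluctuations of random matrices II: Unitary random matrices,
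\emph{Adv. Math.} \textbf{209} (2007).

\bibitem[Ra]{Ra} F. R\u adulescu, Combinatorial aspects of Connes's embedding
conjecture and asymptotic distribution of traces of products of unitaries, in
\emph{Operator Theory 20}, Theta, Bucharest, 2006.

\bibitem[Th]{Th} A. Thom, Convergent sequences in discrete groups,
\emph{Canad. Math. Bull.} \textbf{56} (2013).

\bibitem[Vo]{Vo} D. Voiculescu, Limit laws for random matrices and free
products, \emph{Invent. Math.} \textbf{104} (1991).

\end{thebibliography}
\end{document}
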